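# The sharp Hardy uncertainty principle for Schrödinger equations with variable coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a solution of $\partial_tu=i(\operatorname{div}(A\nabla u)+V(x)u)$ vanishes if it has sufficiently strong Gaussian decay at two times, provided $A$ is Lipschitz and $|x||\nabla A|$ is small at infinity. No structural or nontrapping condition is needed. If $|x||\nabla A|\to0$, the threshold is exactly Hardy's. Two counterexamples complement this result. In dimensions $n\ge3$, smallness of $|x||\nabla A|$ cannot be replaced by boundedness. For merely bounded time-dependent potentials, uniqueness fails even when $A=I$.

## 1. Introduction

Consider
$$\partial_tu=i(\mathcal L+V)u\quad\text{on }[0,T]\times\mathbb R^n,\qquad \mathcal L=\operatorname{div}(A(x)\nabla),\tag{1.1}$$
where $A$ is real, symmetric and locally Lipschitz, and $\lambda I\le A\le\Lambda I$ with $\lambda>0$. Solutions are distributional solutions in $C([0,T];L^2)$. Put
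$$\delta_*(A)=\operatorname*{ess\,sup}_{\mathbb R^n}|x||\nabla A|,\qquad \delta_\infty(A)=\lim_{R\to\infty}\operatorname*{ess\,sup}_{|x|>R}|x||\nabla A|,\qquad \rho(x)^2=x\cdot A(x)^{-1}x .$$

### Previous results

For $A=I$, Escauriaza, Kenig, Ponce and Vega [EKPV2] proved that $u\equiv0$ if $e^{\alpha|x|^2}u(0),\,e^{\beta|x|^2}u(T)\in L^2$ and $16T^2\alpha\beta>1$. Their potential is bounded. It must either vanish at infinity in $L^1_tL^\infty_x$, or be a real time-independent potential plus a term with Gaussian decay. Free Gaussians show that uniqueness fails when $16T^2\alpha\beta<1$.

For variable $A$, the best results I know are the following, with $T=1$.

* Federico, Li and Yu [FLY] assume that $A\in C^3$ has bounded derivatives, that $\delta_*(A)$ is small, and that $V(x)$ is real and bounded. They prove uniqueness if $e^{k|x|^3}u(0),\,e^{k|x|^3}u(1)\in L^2$ for all $k$. They reach a Gaussian rate, with a large constant, when $A=a_{11}(x_1)\oplus\widetilde A(x')$. They ask whether smallness of $\delta_*$ can be replaced by smallness, or by finiteness, of $\delta_\infty$.
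* Fanelli, Song, Wang, Zheng and Zhou [FSWZZ] lower the weight to $e^{\sigma|x|^{2+\vartheta}}$, for any $\sigma,\vartheta>0$. They assume that $\langle x\rangle^3(|\nabla A|+|\nabla^2A|+|\nabla^3A|)$ is globally small. For block-diagonal perturbations of size $\varepsilon$ they obtain the Gaussian condition $\alpha=\beta>\frac12+O(\varepsilon)$, whereas Hardy's threshold is $\frac14$. They also allow magnetic potentials, which are not considered here.

### New results

**Theorem 1.** *Let $n\ge1$. There are $\delta_0,C_0>0$, depending only on $n,\lambda,\Lambda$, with the following property. Let $V=V_1(x)+V_2(t,x)$ be complex-valued, with $V_1\in L^\infty$. Assume one of:*

*(i) $\delta_\infty(A)\le\delta_0$ and $V_2=0$;*

*(ii) $\delta_*(A)\le\delta_0$ and $e^{c|x|^2}V_2\in L^\infty$ for some $c>0$.*

*Let $u$ solve (1.1), with $e^{\alpha\rho^2}u(0),\,e^{\beta\rho^2}u(T)\in L^2$ for some $\alpha,\beta>0$ such that*
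$$16\,T^2\alpha\beta>\Big(\frac\alpha\beta+\frac\beta\alpha\Big)^{C_0\,\delta_\infty(A)}.\tag{1.2}$$
*Then $u\equiv0$.*

Thus a fixed Gaussian rate suffices, without structural assumptions and with only Lipschitz regularity. If $|x||\nabla A|\to0$, then (1.2) is the **sharp condition $16T^2\alpha\beta>1$**. If moreover $A\to I$ at infinity, $\rho$ may be replaced by $|x|$.

In case (i) there is no smallness condition on any compact set, so trapping is allowed. This answers the question of [FLY] about small $\delta_\infty$ affirmatively. Remark 5.2 treats block-diagonal matrices and improves $\frac12+O(\varepsilon)$ to $\frac14+O(\varepsilon)$.

The question about finite $\delta_\infty$ has a negative answer. Let $S^m$ denote the smooth functions satisfying $|\nabla^kf|\le C_k\langle x\rangle^{m-k}$ for all $k\ge0$.

**Theorem 2.** *Let $n\ge3$ and $N\ge1$. There are a uniformly elliptic real symmetric $A\in S^0$, a real $V\in S^{-2}$, and a smooth real $U\not\equiv0$ such that $(\mathcal L+V)U=0$ on $\mathbb R^n$ and $|U|\le Ce^{-|x|^N}$.*

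Here $u(t)=U$ solves (1.1), and $\delta_*(A)<\infty$. Rapidly decaying solutions of this kind were known on the cylinder $\mathbb T^2\times\mathbb R$ [KLP, DJ].

It was suggested in [EKPV1] that Hardy's principle should hold for bounded potentials. The next result shows that the time-dependent part of the potential needs a further restriction.

**Theorem 3.** *Let $A=I$, $n\ge1$, and let $k\ge0$ be an integer. There are a smooth bounded complex $V(t,x)$ and a solution $u\in C([0,1];H^k)$ of (1.1) such that $u(0)=u(1)$ is nonzero and compactly supported.*

I do not settle the case of equality in (1.2), or whether its right side can be replaced by $1$ when $\delta_\infty>0$.

### Method and credit

Weights $a(t)|x|^2$, the inequality (3.1) with $\gamma=1$, the symmetric and skew-symmetric decomposition, and parabolic regularization come from [EKPV1, EKPV2]. The proof in [EKPV2] also uses translated weights and the Appell transform, which are adapted to constant coefficients.

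We use a Carleman estimate that stays uniform as $a(t)$ concentrates at one time. A continuity argument moves from a small constant $a$ to such a concentrating family. Condition (1.2) ensures that the whole path is compatible with the decay at both ends.

Lemma 2.1 is a form of the Davies–Gaffney estimate [Da]. The elliptic lifting in Section 5 is classical; see [Li]. The counterexamples use the idea of switching between modes, due to Pliś [Pl] and Meshkov [Me].

**Notation.** We write $P=\partial_t-i\mathcal L$, $|\xi|_A^2=A\xi\cdot\bar\xi$, $Q=(0,1)\times\mathbb R^n$ and $\ell=\alpha/\beta+\beta/\alpha\ge2$. The norms of $L^2(\mathbb R^n)$ and $L^2(Q)$ are $\|\cdot\|$ and $\|\cdot\|_Q$. In Sections 2–5, the constants $C,C_1,C_2,\dots$ depend only on $n,\lambda,\Lambda$. The scaling $u(Tt,\sqrt T x)$ preserves $\delta_*$ and $\delta_\infty$ and multiplies $\alpha,\beta$ by $T$. We may therefore take $T=1$ in proofs.

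## 2. Preliminaries

Under our hypotheses $\nabla A$ is bounded, so $\mathcal L\le0$ is self-adjoint with domain $H^2$. Let $\mathcal B=\mathcal L+V_1$. By the Dyson series, $e^{z\mathcal B}$ is a strongly continuous semigroup on $\operatorname{Re}z\ge0$. For $\operatorname{Re}z>0$ it is holomorphic and maps $L^2$ to $H^2$.

**Lemma 2.1.** *Let $p\ge0$ be locally Lipschitz with $|\nabla p|_A^2\le\kappa p$. Let $\sigma>0$ and $e^{\sigma p}w\in L^2$.*

*(a) If $\operatorname{Re}z>0$ and $\tau^{-1}=\sigma^{-1}+\kappa|z|^2/\operatorname{Re}z$, then*
$$\|e^{\tau p}e^{z\mathcal B}w\|\le e^{|z|\|V_1\|_\infty}\|e^{\sigma p}w\|.$$

*(b) If $0<\tau<\sigma$, then $\|e^{\tau p}(e^{\varepsilon\mathcal B}w-w)\|\to0$ as $\varepsilon\downarrow0$. For small $\varepsilon$ we also have $\|e^{\tau p}\nabla e^{\varepsilon\mathcal B}w\|\le C_\varepsilon\|e^{\sigma p}w\|$. The constant and the range of $\varepsilon$ depend on $p$ only through $\kappa$.*

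*Proof.* (a) For $0\le s\le1$ put $w_s=e^{sz\mathcal B}w$ and $\phi=\tau_s\min(p,R)$, where $\tau_s^{-1}=\sigma^{-1}+s\kappa|z|^2/\operatorname{Re}z$. Integration by parts gives
$$\frac12\frac d{ds}\|e^\phi w_s\|^2\le\int e^{2\phi}\Big[-\operatorname{Re}z\,|\nabla w_s|_A^2+2|z||\nabla\phi|_A|w_s||\nabla w_s|_A+(\partial_s\phi+|z|\|V_1\|_\infty)|w_s|^2\Big].$$
Since $\partial_s\phi+|z|^2|\nabla\phi|_A^2/\operatorname{Re}z\le0$, the right side is at most $|z|\|V_1\|_\infty\|e^\phi w_s\|^2$. Integrate in $s$ and let $R\to\infty$.

(b) Fix $\tau'\in(\tau,\sigma)$. Convergence follows from Hölder's inequality, convergence in $L^2$, and the bound with weight $e^{\tau'p}$ given by (a). For small $\varepsilon$, part (a) and Cauchy's formula on $|z-\varepsilon|=\varepsilon/2$ bound both $w^\varepsilon=e^{\varepsilon\mathcal B}w$ and $\mathcal Lw^\varepsilon$ in $L^2(e^{2\tau'p}dx)$. Pairing $\mathcal Lw^\varepsilon$ with $e^{2\tau\min(p,R)}w^\varepsilon$ and letting $R\to\infty$ gives the gradient bound. ∎

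**From here to the end of Section 4, assume $\delta_*(A)\le\delta$, where $0<\delta\le\delta_1$ and $\delta_1=\delta_1(n,\lambda,\Lambda)$ is small.**

Fix an even mollifier $\varrho\ge0$ of integral one, supported in $|x|<1/2$. Fix a smooth $\chi$ with $0\le\chi\le1$, $\chi=0$ near $\{|x|\le1\}$, and $\chi=1$ for $|x|\ge2$. Define
$$G(x)=|x|^{-n}\int\varrho\Big(\frac{y-x}{|x|}\Big)A(y)^{-1}dy,\qquad q(x)=x\cdot G(x)x,\qquad q_N=(1-\delta\chi(x/N))\,q .$$
The oscillation of $A^{-1}$ on $B(x,|x|/2)$ is at most $C\delta$, and the $x$-derivatives of the kernel have integral zero. Hence
$$|G-A^{-1}|+|x||\nabla G|+|x|^2|\nabla^2G|\le C\delta.$$
It follows that $q_N\in C^{1,1}$ and
$$|q-\rho^2|\le C\delta\rho^2,\qquad \tfrac12q\le q_N\le\min\{q,\,(1-\delta)q+CN^2\},\qquad q_N=q\ \text{ for }|x|\le N.\tag{2.1}$$

For $p=q_N$ we have, uniformly in $N$,
$$p=\rho^2+O(\delta|x|^2),\qquad \nabla p=2A^{-1}x+O(\delta|x|),\qquad \nabla^2p=2A^{-1}+O(\delta).$$
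Put $X=\frac12A\nabla p$ and $W=|\nabla p|_A^2$. Then $X=x+O(\delta|x|)$ and $\nabla W=8A^{-1}x+O(\delta|x|)$. Almost everywhere,
$$|\nabla X-I|+|X\cdot\nabla A|\le C\delta,\qquad |W-4p|+|X\cdot\nabla W-8p|\le C\delta p,\qquad|\nabla W|^2\le Cp.\tag{2.2}$$

## 3. A uniform Carleman estimate

Let $\gamma=1-C_1\delta$, where $C_1$ is fixed in the next proof. We take $\delta_1$ so small that $\gamma\ge3/4$. A *profile* is a positive function $a\in C^2[0,1]$ such that $b=a'/a$ satisfies
$$b'-\frac{b^2}{2\gamma}+32\gamma a^2\ge0.\tag{3.1}$$
Equivalently, $a''-(1+\frac1{2\gamma})a'^2/a+32\gamma a^3\ge0$. So positive constants are profiles, and adding a positive constant to a profile gives a profile.

For $E\ge2$, call a profile *$E$-regular* if $a\ge1/E$ on $[0,1]$ and $a+|b|\le E$ on $[0,1/E]\cup[1-1/E,1]$. No upper bound is imposed in the middle of the interval.

**Proposition 3.1.** *Let $a$ be an $E$-regular profile and $\phi=a(t)q_N(x)$. Let $v\in C([0,1];L^2)$ satisfy*
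$$|Pv|\le M|v|+|F|.\tag{3.2}$$
*Suppose that, for some $\sigma>1$, we have $e^{\sigma\phi}v,\,e^{\sigma\phi}F\in L^2(Q)$ and $(e^{\sigma\phi}v)(j)\in L^2$ for $j=0,1$. Then*
$$\|e^\phi v\|_Q^2+\big\|\sqrt{t(1-t)}\,\nabla(e^\phi v)\big\|_Q^2\le C'\Big(\sum_{j=0,1}\|(e^\phi v)(j)\|^2+\|e^\phi F\|_Q^2+\max(a^2+b^2)\,\|v\|_Q^2\Big),\tag{3.3}$$
*where $C'$ depends only on $A,\delta,E,M$.*

*Proof.* Write $p=q_N$, $f=e^\phi v$, $g=e^\phi Pv$ and $H(t)=\|f(t)\|^2$. In Steps 1–3, $v$ is any element of $H^1((0,1);H^2)$ with bounded spatial support.

**Step 1: smoothing the vector field.** Let $K\ge E$ be large, and put $I_K=[0,1/K]\cup[1-1/K,1]$. Define $\zeta$ by
$$\zeta(0)=0,\qquad\zeta'(t)=(1-Kt)_+-(1-K(1-t))_+ .$$
Then $\zeta(1)=0$, $\zeta''=-K\mathbf 1_{I_K}$, and $\zeta=1/(2K)$ outside $I_K$. Put $h=(\zeta/a)^{1/2}$. We have $ah^2\le1$, and $h\|\nabla A\|_\infty\le1$ for large $K$.

Set $Y(t,x)=\int X(x-h(t)y)\varrho(y)\,dy$. Since $X-x$ has Lipschitz constant at most $C\delta$ and $\varrho$ is even,
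$$|Y-X|\le C\delta h,\quad|\nabla Y-I|+|Y\cdot\nabla A|\le C\delta,\quad|\nabla\operatorname{div}Y|\le C\delta/h,\quad|Y_t|\le C\delta|h'|.\tag{3.4}$$

**Step 2: a differential inequality.** For a real vector field $Z$, let $\Gamma_Z=-i(2Z\cdot\nabla+\operatorname{div}Z)$, a symmetric operator. Conjugating $P$ by $e^\phi$ gives
$$f_t=i(\mathcal L+a^2W)f+aSf+\tilde g,\qquad S=2\Gamma_Y+bp,\qquad\tilde g=g+2a\Gamma_{X-Y}f.\tag{3.5}$$
Put $J=\operatorname{Im}(\bar f\nabla f)$ and
$$D(t)=\langle Sf,f\rangle=\int\big(4Y\cdot J+bp|f|^2\big).$$
This function is bounded and locally absolutely continuous on $(0,1)$. Since $2a\|Sf\|^2+2\operatorname{Re}\langle\tilde g,Sf\rangle\ge-\|\tilde g\|^2/(2a)$,
$$D'\ge\langle S_tf,f\rangle+2\operatorname{Re}\langle i(\mathcal L+a^2W)f,Sf\rangle-\frac{\|\tilde g\|^2}{2a}.$$
Integration by parts gives the following identities, with summation over repeated indices:
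$$\langle S_tf,f\rangle=\int\big(4Y_t\cdot J+b'p|f|^2\big),\qquad 2\operatorname{Re}\langle i(\mathcal L+a^2W)f,bpf\rangle=4b\int X\cdot J,$$
$$\begin{aligned}2\operatorname{Re}\langle i(\mathcal L+a^2W)f,2\Gamma_Yf\rangle=4\operatorname{Re}\int\Big[&2A_{jk}\,\partial_kY_l\,\partial_jf\,\partial_l\bar f-(Y\cdot\nabla A_{jk})\,\partial_jf\,\partial_k\bar f\\&+\bar f\,A\nabla f\cdot\nabla\operatorname{div}Y+a^2(Y\cdot\nabla W)|f|^2\Big].\end{aligned}$$
By (2.2), (3.4) and $ah^2\le1$,
$$|X\cdot J|\le(1+C\delta)\sqrt p\,|f||\nabla f|_A,\qquad a^2|(Y-X)\cdot\nabla W|\le C\delta(a^2p+h^{-2}),$$
$$(|Y_t|+|\nabla\operatorname{div}Y|)|f||\nabla f|\le C\delta\big(|\nabla f|^2+(h^{-2}+h'^2)|f|^2\big),$$
$$\|\tilde g\|^2/(2a)\le\|g\|^2/a+C\delta^2\big(\|\nabla f\|^2+h^{-2}H\big).$$
With $\mathcal R=C(h^{-2}+h'^2)H+\|g\|^2/a$, we obtain
$$\begin{aligned}D'+\mathcal R&\ge\int\Big[(8-C\delta)|\nabla f|_A^2-(4+C\delta)|b|\sqrt p\,|f||\nabla f|_A+\big(b'+(32-C\delta)a^2\big)p|f|^2\Big]\\&\ge\int\Big[\delta|\nabla f|_A^2+\big(b'-(\tfrac12+C\delta)b^2+(32-C\delta)a^2\big)p|f|^2\Big].\end{aligned}$$
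So far (3.1) has not been used. Choose $C_1=2C+2$, with $C$ from the last line, and put $m=(a^2+b^2)/a\ge1/E$. Then (3.1) gives
$$D'+\mathcal R\ge\delta\int\big(|\nabla f|_A^2+m\phi|f|^2\big).\tag{3.6}$$

**Step 3: integration in time.** In this step the constants $C',c'>0$ are independent of $K$. From (3.5),
$$H'=2aD+8a\int(X-Y)\cdot J+2\operatorname{Re}\langle g,f\rangle.$$
Consequently
$$\Big|D-\frac{H'}{2a}\Big|\le C\delta h\|\nabla f\|\|f\|+\frac{\|g\|\|f\|}a\le\frac\delta2\,\zeta\int|\nabla f|_A^2+C'(H+\|g\|^2).$$
We also have $\int_0^1\zeta D'=-\int_0^1\zeta'D$, $|\zeta'|\le1$, and
$$-\int_0^1\frac{\zeta'H'}{2a}=\frac{H(0)}{2a(0)}+\frac{H(1)}{2a(1)}+\int_{I_K}\frac{-K-\zeta'b}{2a}\,H.$$
Finally, $\zeta(h^{-2}+h'^2)=a+(\zeta'-\zeta b)^2/(4a)\le C'm$. Multiplying (3.6) by $\zeta$ and integrating therefore gives
$$\frac\delta2\iint\zeta|\nabla f|_A^2+\delta\iint\zeta\phi\,m|f|^2+\frac K{2E}\int_{I_K}H\le C'\Big(H(0)+H(1)+\|g\|_Q^2+\iint m|f|^2\Big).$$

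On $I_K$ we have $m\le E+E^3$. Outside $I_K$ we have $\zeta\phi\ge K$ wherever $\phi\ge2K^2$. So the last two terms on the left together dominate $c'K\iint_{\phi\ge2K^2}m|f|^2$. On the remaining set,
$$\iint_{\phi<2K^2}m|f|^2\le e^{4K^2}E\max(a^2+b^2)\|v\|_Q^2.$$
For large $K$ we can thus absorb $C'\iint m|f|^2$, and we obtain
$$K\|f\|_Q^2+\|\sqrt\zeta\,\nabla f\|_Q^2\le C'\big(H(0)+H(1)+\|g\|_Q^2\big)+C'Ke^{4K^2}\max(a^2+b^2)\|v\|_Q^2.\tag{3.7}$$

**Step 4: approximation.** Let $v$ be as in the statement. Then $v_\varepsilon=e^{\varepsilon\mathcal L}v$ belongs to $H^1((0,1);H^2)$, and $Pv_\varepsilon=e^{\varepsilon\mathcal L}Pv$. Lemma 2.1, with $V_1=0$, applies to the weights $\phi(t,\cdot)$ with a constant $\kappa$ independent of $t$.

Apply (3.7) to $(1-\chi(x/R))v_\varepsilon$. For small fixed $\varepsilon$, the lemma shows that $e^\phi[\mathcal L,\chi(\cdot/R)]v_\varepsilon\to0$ in $L^2(Q)$ as $R\to\infty$. Next let $\varepsilon\to0$. The right side of (3.7) converges by the same lemma and dominated convergence, and the left side is lower semicontinuous. So (3.7) holds for $v$.

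Now use $\|g\|_Q^2\le2M^2\|f\|_Q^2+2\|e^\phi F\|_Q^2$, and fix $K$ large enough to absorb the first term. Since $\zeta\ge t(1-t)/(2K)$, this proves (3.3). ∎

The proposition assumes that $v$ already has the decay being estimated. The next lemma removes this assumption along a continuous family of profiles.

**Lemma 3.2.** *Let $a_s$, $0\le s\le1$, be profiles depending continuously on $s$ in the uniform norm. Let $v\in C([0,1];L^2)$ satisfy (3.2) and $e^{a_0q}v\in L^2(Q)$. Suppose that $e^{a_sq}F\in L^2(Q)$ and $e^{a_s(j)q}v(j)\in L^2$ for all $s$ and $j=0,1$. Then (3.3) holds with $\phi=a_sq$ for every $s$, with the constant $C'$ belonging to the profile $a_s$.*

*Proof.* Suppose that $e^{a_sq}v\in L^2(Q)$ and $(1-\delta/2)a_{s'}\le a_s$. Put $\sigma=(1-\delta/2)/(1-\delta)>1$. By (2.1), for each $N$,
$$\sigma a_{s'}q_N\le\min(a_s,a_{s'})\,q+\text{const}.$$
So Proposition 3.1 applies with $\phi=a_{s'}q_N$. Its constant is independent of $N$, and $q_N\le q$. Letting $N\to\infty$ gives (3.3) for $\phi=a_{s'}q$. In particular $e^{a_{s'}q}v\in L^2(Q)$. By uniform continuity and positivity of the family, finitely many such steps reach any $s$. ∎

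**Lemma 3.3.** *Let $u$ solve (1.1) on $[0,1]$, with $V_1$ and $e^{c|x|^2}V_2$ bounded. If $e^{c|x|^2}u(j)\in L^2$ for $j=0,1$, where $c>0$, then $e^{\eta q}u\in L^2(Q)$ for some $\eta>0$.*

*Proof.* For $0<\varepsilon\le1$ put $u_\varepsilon=e^{\varepsilon\mathcal B}u$. Duhamel's formula gives
$$u_\varepsilon(t)=e^{(\varepsilon+it)\mathcal B}u(0)+i\int_0^te^{(\varepsilon+i(t-s))\mathcal B}(V_2u)(s)\,ds.$$
By Lemma 2.1(a), $e^{\eta_\varepsilon q}u_\varepsilon\in L^2(Q)$ for some $\eta_\varepsilon>0$.

Moreover $Pu_\varepsilon=iV_1u_\varepsilon+F_\varepsilon$, with $F_\varepsilon=ie^{\varepsilon\mathcal B}(V_2u)$. The same lemma gives a fixed $\eta>0$ for which $\|e^{\eta q}F_\varepsilon\|_Q$ and $\|e^{\eta q}u_\varepsilon(j)\|$ are bounded uniformly in $\varepsilon$. Apply Lemma 3.2 to the constant profiles between $\min(\eta_\varepsilon,\eta)$ and $\eta$. This bounds $\|e^{\eta q}u_\varepsilon\|_Q$ uniformly in $\varepsilon$. Let $\varepsilon\to0$. ∎

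## 4. Concentrating the weight

**Proposition 4.1.** *There is a constant $C_2$ with the following property. Let $v\in C([0,T];L^2)$ satisfy (3.2), where $F\in L^2_{t,x}$ vanishes for $|x|>R$, with $R\ge0$. Suppose that $e^{\eta q}v\in L^2_{t,x}$ for some $\eta>0$, and that*
$$e^{\alpha\rho^2}v(0),\ e^{\beta\rho^2}v(T)\in L^2,\qquad16T^2\alpha\beta>\ell^{C_2\delta}.$$
*Then $v(t)$ vanishes on $|x|>CR$ for all $t$ in some nonempty open interval. In particular, if $F=0$, then $v(t)=0$ on that interval.*

*Proof.* Take $T=1$. For $z\in\mathbb C$ with $y=\operatorname{Im}z>0$, let
$$a_z(t)=\frac{y^{2\gamma-1}}{4|t-z|^{2\gamma}}.$$
Then $b=-2\gamma(t-\operatorname{Re}z)/|t-z|^2$, and
$$b'-\frac{b^2}{2\gamma}+32\gamma a_z^2=\frac{2\gamma}{y^2}\Big[\Big(\frac y{|t-z|}\Big)^{4\gamma}-\Big(\frac y{|t-z|}\Big)^4\Big]\ge0.$$
So $a_z$ is a profile.

For $c>0$ consider the path
$$z(\vartheta)=\frac{ce^{i\vartheta}}{1+ce^{i\vartheta}},\qquad0<\vartheta<\pi.$$
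With $d=|1+ce^{i\vartheta}|\le1+c$, we have $|z|=c/d$, $|1-z|=1/d$ and $y=c\sin\vartheta/d^2$. Hence, along the whole path,
$$a_z(0)\le\frac{(1+c)^{2-2\gamma}}{4c},\qquad a_z(1)\le\frac{c\,(1+1/c)^{2-2\gamma}}4.\tag{4.1}$$

By (2.1), $q\le(1+C\delta)\rho^2$. For $c=\sqrt{\beta/\alpha}$ we have $\alpha c=\beta/c=\sqrt{\alpha\beta}$ and $(1+c^{\pm1})^2\le4\ell\le\ell^3$. Also $1+C\delta\le\ell^{2C\delta}$. Take $C_2=6C_1+4C$. Then the two bounds in (4.1) are strictly smaller than $\alpha/(1+C\delta)$ and $\beta/(1+C\delta)$, respectively.

These strict inequalities persist for $c$ in an open interval. Fix any such $c$. Decrease $\eta$ so that they also persist after adding $\eta$ to the two bounds.

As $\vartheta\to\pi$, $a_{z(\vartheta)}\to0$ uniformly on $[0,1]$. Indeed, if $c\ne1$ then $z\to c/(c-1)\in\mathbb R\setminus[0,1]$. If $c=1$ then $y\to\infty$, and $a_z\le1/(4y)$. Thus the profiles $a=\eta+a_{z(\vartheta)}$ form a continuous family starting from the constant $\eta$. Lemma 3.2 gives (3.3) with $\phi=aq$ for every $\vartheta\in(0,\pi)$.

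Now let $\vartheta\to0$, so that $z\to t_0=c/(1+c)\in(0,1)$. For small $\vartheta$ the profiles are $E$-regular with one fixed $E$. They satisfy $a\le\eta+1/(4y)$ and $|b|\le2/y$. With $m_0=\max_{|x|\le R}q$, estimate (3.3) gives
$$\|e^{aq}v\|_Q^2\le C''y^{-2}e^{m_0/(2y)},$$
where $C''$ is independent of $\vartheta$.

For $|t-\operatorname{Re}z|<y$ we have $a\ge1/(8y)$. So, for every $m_1>2m_0$,
$$\frac1{2y}\int_{|t-\operatorname{Re}z|<y}\int_{q\ge m_1}|v|^2\,dx\,dt\le C''y^{-3}e^{-(m_1-2m_0)/(4y)}\longrightarrow0.$$
Since $v$ is continuous in $L^2$, it follows that $v(t_0)=0$ on $\{q>2m_0\}$. As $c$ varies, $t_0$ fills an open interval. ∎

## 5. Proof of Theorem 1

We first move the smallness assumption to infinity.

**Lemma 5.1.** *There are $\delta_0\in(0,\delta_1]$ and $C_3\ge C_2$, depending only on $n,\lambda,\Lambda$, such that the following holds when $\delta_\infty(A)\le\delta_0$. Let $w\in C([0,T];L^2)\cap L^2((0,T);H^1_{\rm loc})$ satisfy $|Pw|\le M|w|$. Suppose that $e^{\eta|x|^2}w\in L^2_{t,x}$ for some $\eta>0$, and that*
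$$e^{\alpha\rho^2}w(0),\ e^{\beta\rho^2}w(T)\in L^2,\qquad16T^2\alpha\beta>\ell^{C_3\delta_\infty(A)}.$$
*Then $w(t)$ is supported in a fixed ball for all $t$ in some nonempty open interval.*

*Proof.* Choose $\delta'\in(\delta_\infty,2\delta_0]$ such that $16T^2\alpha\beta>\ell^{C_3\delta'}$. Choose $R$ such that $|x||\nabla A|\le\delta'$ for $|x|>R/2$. Let $\widetilde A=A$ for $|x|\ge R$. For $|x|<R$ put
$$\widetilde A(x)=\theta(x)A(Rx/|x|)+(1-\theta(x))\lambda I,\qquad\theta(x)=\big(1+\delta'\log(|x|/R)\big)_+ .$$
This matrix is Lipschitz, has the same ellipticity bounds, and satisfies $\delta_*(\widetilde A)\le C_4\delta'$ for some $C_4\ge1$. We take $\delta_0\le\delta_1/(2C_4)$ and $C_3=C_2C_4$.

The function $v=\chi(x/R)w$ is supported where $\widetilde A=A$. It satisfies (3.2) for $\widetilde A$, with $F=[\mathcal L,\chi(\cdot/R)]w\in L^2_{t,x}$ supported in $|x|\le2R$. Apply Proposition 4.1. ∎

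We now prove the theorem, with $T=1$ and $C_0\ge C_3$.

**Case (i).** Put $U(z)=e^{z\mathcal B}u(0)$ and $w(t)=U(\varepsilon+it)=e^{\varepsilon\mathcal B}u(t)$. Then $w\in C([0,1];H^2)$ solves (1.1).

Since $\delta_*(A)<\infty$, Lemma 2.1(a) applies with $p=\rho^2$. With $z=\varepsilon+it$, it gives $w$ some Gaussian decay uniformly on $[0,1]$. With $z=\varepsilon$, it gives $w(0)$ and $w(1)$ decay exponents that tend to $\alpha$ and $\beta$ as $\varepsilon\to0$. Thus Lemma 5.1 applies for small $\varepsilon$.

For some $R$, the holomorphic function $z\mapsto\mathbf 1_{|x|>R}\,U(z)$ therefore vanishes on a segment in $\operatorname{Re}z>0$. So it vanishes on the whole half-plane.

Fix $s>0$ and define
$$\Phi(y,\cdot)=\sum_{k\ge0}\frac{(-1)^ky^{2k}}{(2k)!}\,U^{(k)}(s).$$
Cauchy's estimates give $\|U^{(k)}(s)\|_{H^2}\le C_s\,k!\,(2/s)^k$. Hence $\Phi$ is an entire $H^2$-valued function of $y$. Since $U'=\mathcal BU$,
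$$(\partial_y^2+\mathcal L+V_1)\Phi=0\quad\text{on }\mathbb R^{n+1},\qquad\Phi=0\quad\text{for }|x|>R.$$

We use the classical unique continuation theorem ([AKS]; [Hö, Theorem 17.2.6]). It concerns second-order elliptic equations on a connected open set, with real Lipschitz leading coefficients and bounded lower-order coefficients. It states that an $H^2_{\rm loc}$ solution vanishing on a nonempty open subset vanishes identically. Hence $U(s)=\Phi(0,\cdot)=0$. Letting $s\to0$ gives $u(0)=0$, and so $u\equiv0$.

**Case (ii).** Sections 2–4 apply to $A$ with $\delta=\delta_0$. By Lemma 3.3, $e^{\eta q}u\in L^2(Q)$ for some $\eta>0$.

The value $q(x)$ depends only on $A$ in $B(x,|x|/2)$. So, for $\delta'\in(\delta_\infty,2\delta_0]$ and $k=1-C\delta'$, we have $k\rho^2\le q\le\rho^2/k$ for large $|x|$. We take $\delta_0$ so small that $k\ge1/2$.

Let $a=l^{-2\gamma}$, where $l$ is the positive affine function for which $a(0)=k\alpha$ and $a(1)=k\beta$. Then $b'=b^2/(2\gamma)$, so every positive multiple of $a$ is a profile. Apply Lemma 3.2 to these multiples, starting from one below $\eta$. It gives
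$$e^{aq}u\in L^2(Q),\qquad\nabla u\in L^2_{\rm loc}(Q).$$
In particular, $e^{ka(t)\rho^2}u(t)\in L^2$ for almost every $t$.

Fix $C_0$ large enough that $k^{-4}\le2^{(C_0-C_3)\delta'}$ for all the above $\delta'$. For $\delta'$ close to $\delta_\infty$, condition (1.2) then implies $16k^4\alpha\beta>\ell^{C_3\delta_\infty}$. Lemma 5.1 therefore applies to $u$ on $[t_1,t_2]$, for suitable $t_1$ close to $0$ and $t_2$ close to $1$.

Thus $u$ is compactly supported at two distinct times. Between those times apply Proposition 4.1, with $F=0$ and $\alpha=\beta$ large. It gives $u(t)=0$ for some $t$. Duhamel's formula and Gronwall's inequality give $u\equiv0$. ∎

**Remark 5.2 (block-diagonal matrices).** Let $A=A_1(x')\oplus A_2(x'')$, with $\delta_*(A_i)\le\delta\le\delta_0$ in the respective variables, and let $V$ be as in (ii). Then uniqueness holds whenever $16T^2\alpha\beta>\ell^{C_0\delta}$.

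To see this, define $q$ and $q_N$ as the sums of the corresponding functions for the two blocks. Properties (2.1) and (2.2) pass to the sums. Sections 3 and 4 use only these properties, the regularity $q_N\in C^{1,1}$, and the boundedness of $\nabla A$. So Lemma 3.3 and Proposition 4.1 with $F=0$ apply. For $T=1$ and $\alpha=\beta$, the condition is $\alpha>\frac14+O(\delta)$.

## 6. Proof of Theorem 2

We construct an exponentially decaying solution with a Schwartz potential, and then stretch the radial variable. Put $R_j=4^j$. Throughout this section $j$ is large, and constants do not depend on $j$.

**Lemma 6.1.** *Let $d\theta^2+f(\theta)^2d\omega^2$ be a smooth metric of revolution on the sphere $\mathbb S^d$, $d\ge2$. Suppose that $f(\pi-\theta)=f(\theta)$ and that $f'\ge0$ on $[0,\pi/2]$. Then its Laplacian has real eigenfunctions $Y_j(\theta)=Y_j(\pi-\theta)$, with eigenvalues $-\mu_j^2$, such that*
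$$\mu_j/R_j\to1,\qquad Y_j(0)=1,\qquad c\,\mu_j^{2-2d}\le Y_j^2+\mu_j^{-2}Y_j'^2\le1.$$

*Proof.* Let $Y$ be the regular solution of $Y''+(d-1)(f'/f)Y'+\mu^2Y=0$ with $Y(0)=1$. Put $\mathsf E=Y^2+\mu^{-2}Y'^2$. Differentiation shows that, on $(0,\pi/2]$, $\mathsf E$ is nonincreasing and $f^{2d-2}\mathsf E$ is nondecreasing. The first fact gives $\mathsf E\le1$, hence $Y\ge1/2$ on $[0,1/(2\mu)]$. The second then gives the lower bound.

Write $(Y,-Y'/\mu)=\sqrt{\mathsf E}\,(\cos\varphi,\sin\varphi)$ with $\varphi(0)=0$. Then $|\varphi|<\pi/2$ on $[0,1/(2\mu)]$, and $|\varphi'-\mu|\le C/\theta$. Thus $\varphi(\pi/2)=\pi\mu/2+O(\log\mu)$, and this value is continuous in $\mu$. So for some $\mu_j=R_j+O(j)$ we have $Y'(\pi/2)=0$. Reflect $Y$ across the equator. ∎

By elliptic estimates, each derivative of $Y_j$ is bounded by a power of $R_j$.

**Step 1: a solution outside a sequence of rings.** Write $x=r(\cos\theta,\omega\sin\theta)$, with $\omega\in\mathbb S^{n-2}$. Apply the lemma with $d=n-1$ and with $f(\theta)=\theta$ on $[0,1]$. On that interval $Y_j(\theta)=\mathcal J(\mu_j\theta)$, where $\mathcal J$ is independent of $j$.

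Choose a smooth $\xi$ with $\xi(\theta)=\theta$ on $[0,1]$ and $\xi(\pi-\theta)=-\xi(\theta)$. Let $\Theta(s,\cdot)$ be the flow of $\xi\partial_\theta$ at time $\log s$. On $\mu_j/8\le r\le8\mu_j$ put $\Theta_j=\Theta(r/\mu_j,\theta)$ and
$$g_j=dr^2+\mu_j^2\big(d\Theta_j^2+f(\Theta_j)^2d\omega^2\big),\qquad v_j=e^{-r}Y_j(\Theta_j).$$
These are the pullbacks, by a diffeomorphism, of a product metric and of a harmonic function for it. In Cartesian coordinates set $B_j=\sqrt{\det g_j}\,g_j^{-1}$. Then $\operatorname{div}(B_j\nabla v_j)=0$. Moreover $B_j(x)=B_*(x/\mu_j)$ for one fixed smooth positive definite $B_*$.

For $\theta\le1/8$ we have
$$g_j=dr^2+(d(r\theta))^2+(r\theta)^2d\omega^2,\qquad v_j=e^{-r}\mathcal J(r\theta).$$
Neither depends on $j$. By symmetry the same is true for $\theta\ge\pi-1/8$.

Take a radial partition of unity $\chi_j(r)=\chi_0(r/R_j)$ that passes from $j$ to $j+1$ within $1.9R_j<r<2.1R_j$. For large $r$ put $B=\sum\chi_jB_j$ and $v=\sum\chi_jv_j$. Then $B$ is uniformly elliptic with $S^0$ bounds. Also $|v|\le e^{-r}$ and $|\nabla^kv|\le r^{C_k}e^{-r}$.

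Let $\mathcal K=\{1.9\le r\le2.1,\ 1/8\le\theta\le\pi-1/8\}$. Outside the rings $R_j\mathcal K$, the pair $(B,v)$ coincides locally with some $(B_i,v_i)$. There we have
$$\operatorname{div}(B\nabla v)=0,\qquad|v|+|\nabla v|\ge r^{-C}e^{-r}.\tag{6.1}$$

**Step 2: covering each ring by a larger mode.** Take eigenfunctions $Z_j(\omega)$ of the round sphere $\mathbb S^{n-2}$ as in Lemma 6.1, with eigenvalues $-m_j^2$. For $n=3$, take $Z_j=\cos(R_j\omega)$ and $m_j=R_j$.

The matrix $B$ is invariant under rotations about the axis. It preserves the plane spanned by $\partial_r$ and $\partial_\theta$, and acts on the $\omega$-directions as a scalar $\nu(r,\theta)$. For any $F=F(r,\theta)$,
$$\operatorname{div}\big(B\nabla(FZ_j)\big)=\Big(\operatorname{div}(B\nabla F)-\frac{\nu m_j^2}{r^2\sin^2\theta}F\Big)Z_j,\tag{6.2}$$
and $\operatorname{div}(B\nabla F)$ does not depend on $\nu$.

Let $\Omega=\{1.5<r<3,\ 1/16<\theta<\pi-1/16\}$. The sets $R_j\Omega$ are disjoint. Choose cutoffs $\sigma_1,\sigma_2,\sigma_3\in C_c^\infty(\Omega;[0,1])$ depending only on $(r,\theta)$, with $\sigma_1=1$ near $\mathcal K$ and $\sigma_{i+1}=1$ near $\operatorname{supp}\sigma_i$. Write $\sigma_{ij}(x)=\sigma_i(x/R_j)$. On $R_j\Omega$ put
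$$\psi_j=-r+\eta R_j(2\sigma_{1j}-1),\qquad\nu_j=\frac{r^2\sin^2\theta}{m_j^2}\big(B\nabla\psi_j\cdot\nabla\psi_j+\operatorname{div}(B\nabla\psi_j)\big).$$
Fix $\eta\in(0,1/2)$ so small that $|\nabla\psi_j|\ge1/2$. Since $\operatorname{div}(B\nabla\psi_j)=O(R_j^{-1})$, the functions $\nu_j$ lie between two positive constants. They also have uniform $S^0$ bounds.

Obtain $B'$ from $B$ by replacing $\nu$ with $\sigma_{3j}\nu_j+(1-\sigma_{3j})\nu$ on each $R_j\Omega$. Then $\operatorname{div}(B'\nabla v)=\operatorname{div}(B\nabla v)$. By (6.2), $\operatorname{div}(B'\nabla(e^{\psi_j}Z_j))=0$ near $\operatorname{supp}\sigma_{2j}$. Set
$$w=v+\sum_j\sigma_{2j}e^{\psi_j}Z_j,\qquad\mathcal E=\operatorname{div}(B'\nabla w).$$
Then $|w|\le2e^{-r/2}$. The error $\mathcal E$ is supported on two kinds of sets.

* On $R_j\mathcal K$, the error comes from $v$, and the mode $e^{\psi_j}Z_j$ dominates. Put $\mathfrak m=e^{-r+\eta R_j}$ there.
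* On $\operatorname{supp}\nabla\sigma_{2j}$, the error comes from that mode. Here $e^{\psi_j}=e^{-r-\eta R_j}$, so $v$ dominates. Put $\mathfrak m=e^{-r}$ there.

By Lemma 6.1 and (6.1), on both kinds of sets
$$|w|+|\nabla w|\ge R_j^{-C}\mathfrak m,\qquad|\nabla^kw|\le R_j^{C_k}\mathfrak m,\qquad|\nabla^k\mathcal E|\le R_j^{C_k}e^{-\eta R_j}\mathfrak m.\tag{6.3}$$

**Step 3: an exact solution on $\mathbb R^n$.** Fix a large $R=R_{j_0}$. Extend $B'$ and $w$ smoothly from $\{r\ge R\}$ to $\mathbb R^n$, keeping $B'$ positive definite. On $R\le r\le1.2R$ we have $w=v$, so $(w,\nabla w)\ne0$ there.

Take a cutoff equal to $1$ for $r\le R$ and to $0$ for $r\ge1.2R$. Multiply it by a sufficiently small regular value of $w$, which exists by Sard's theorem, and subtract the product from $w$. Now $(w,\nabla w)\ne0$ throughout $\{r\le1.2R\}$. Hence this holds on the whole support of the new error $\mathcal E=\operatorname{div}(B'\nabla w)$.

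The function
$$h=\frac{\mathcal E}{w^2+B'\nabla w\cdot\nabla w},$$
taken to be zero outside $\operatorname{supp}\mathcal E$, is therefore smooth. By (6.3), $hw$ and $\nabla h\cdot B'\nabla w$ are Schwartz functions. So $B''=e^{-hw}B'$ is uniformly elliptic and belongs to $S^0$. Direct calculation gives
$$\operatorname{div}(B''\nabla w)+V_0w=0,\qquad V_0=e^{-hw}(\nabla h\cdot B'\nabla w-hw),$$
and $V_0$ is a real Schwartz function.

**Step 4: stretching.** The diffeomorphism $\Psi(x)=\langle x\rangle^Nx$ has derivative $\langle x\rangle^N\Sigma$, where $\Sigma=I+N\,x\otimes x/\langle x\rangle^2$. Put
$$A=\Sigma^{-1}(B''\circ\Psi)\Sigma^{-1},\qquad\kappa=(\det D\Psi)^{1/2}\langle x\rangle^{-N},\qquad\tilde w=w\circ\Psi.$$
Then $A\in S^0$ is uniformly elliptic. Changing variables gives
$$\operatorname{div}(\kappa^2A\nabla\tilde w)+\kappa^2\langle x\rangle^{2N}(V_0\circ\Psi)\tilde w=0.$$
Hence $U=\kappa\tilde w$ satisfies $(\mathcal L+V)U=0$, with
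$$V=\langle x\rangle^{2N}V_0\circ\Psi-\kappa^{-1}\mathcal L\kappa\in S^{-2}.$$
Finally, $U\not\equiv0$ and $|U|\le C\kappa e^{-|x|^{N+1}/2}\le Ce^{-|x|^N}$. ∎

## 7. Proof of Theorem 3

It suffices to treat $n=1$. In higher dimensions use the solution $\prod_lu(t,x_l)$ and the potential $\sum_lV(t,x_l)$.

**Two free waves.** Let $u_0(x)=\mathbf 1_{x>0}\,x^ke^{-Lx}\chi(x)$, where now $\chi\in C_c^\infty$ equals $1$ near $0$. Then $u_0\in H^k$. For $j=0,1$ put $v_j(t)=e^{i(t-j)\partial_x^2}u_0$. With $s=t-j$,
$$v_j=\frac{e^{ix^2/(4s)}}{\sqrt{4\pi is}}\int_0^\infty e^{-zy}G_s(y)\,dy,\qquad z=L+\frac{ix}{2s},\qquad G_s(y)=y^k\chi(y)e^{iy^2/(4s)}.$$
Let $1/4\le t\le3/4$. After $k+1$ integrations by parts, the integral equals $z^{-k-1}(k!+O(1/L))$, uniformly in $t$ and $x$. Fix $L$ large and put $m=\langle x\rangle^{-k-1}$. Differentiating under the integral and integrating by parts in the same way, we obtain
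$$|v_j|\ge cm,\qquad\partial_xv_j=\frac{ix}{2(t-j)}v_j+O(m),\qquad|\partial_t^a\partial_x^bv_j|\le C_{ab}\langle x\rangle^{2a+b}m.\tag{7.1}$$

**Gluing.** Let $\theta(t)$ be smooth, with $0\le\theta\le1$, $\theta=1$ for $t\le1/3$ and $\theta=0$ for $t\ge2/3$. Put $v=\theta v_0+(1-\theta)v_1$ and $\mathcal S=[1/3,2/3]\times\mathbb R$. On $\mathcal S$ the numbers $1/t$ and $1/(t-1)$ are bounded and uniformly separated. So (7.1) gives, for some $R$ and all $|x|\ge R$,
$$|v|+\langle x\rangle^{-1}|v_x|\ge cm.\tag{7.2}$$

Choose a smooth $\sigma\ge0$ that is positive exactly on the rectangle $(1/3,2/3)\times(-R,R)$. Replace $v$ by $v+\sigma(c_0+c_1x)$. If the new function and its $x$-derivative both vanish at a point of the rectangle, then $(c_0,c_1)\in\mathbb C^2$ is a smooth function of that point. Such pairs form a null set, and we choose $(c_0,c_1)$ outside it.

At $t=1/3$ and $t=2/3$, $v$ has no zeros by (7.1). By compactness, (7.2) now holds on all of $\mathcal S$.

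The error $\mathcal E=v_t-iv_{xx}$ is smooth and supported in $\mathcal S$. On $\mathcal S$, both $v$ and $\mathcal E$ satisfy the derivative bounds in (7.1).

**Turning the error into a potential.** On $\mathcal S$ define
$$\mathcal D=|v_x|^4+\langle x\rangle^4|v|^4\ge c\langle x\rangle^4m^4,\qquad h=\frac{\mathcal E\,\overline{v_x}^{\,2}}{2i\mathcal D},\qquad\psi=hv.$$
Extend $h$ and $\psi$ by zero. They are smooth, and
$$|\partial_t^a\partial_x^bh|\le C_{ab}\langle x\rangle^{2a+b-2}m^{-1},\qquad|\partial_t^a\partial_x^b\psi|\le C_{ab}\langle x\rangle^{2a+b-2}.$$

Put $u=ve^\psi$. Using $\psi_x=h_xv+hv_x$ and $\mathcal E-2ihv_x^2=\mathcal E\langle x\rangle^4|v|^4/\mathcal D$, we find
$$u_t-iu_{xx}=\Big(\frac{\mathcal E\langle x\rangle^4v\bar v^2}{\mathcal D}+\psi_t-i\psi_{xx}-i\psi_x^2-2ih_xv_x\Big)u.$$
Each term in the bracket is smooth, bounded and supported in $\mathcal S$. Define $iV$ to be the bracket.

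For $t\le1/3$ we have $u=v_0$, and for $t\ge2/3$ we have $u=v_1$. On $\mathcal S$, $u$ is smooth and $|\partial_x^bu|\le C\langle x\rangle^{b-k-1}$ for $b\le k$. Hence $u\in C([0,1];H^k)$ solves (1.1), and $u(0)=u(1)=u_0$. ∎
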